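\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hypertexnames=false,colorlinks=true,allcolors=black]{hyperref}

\counterwithin{section}{part}
\renewcommand{\thepart}{\arabic{part}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ini}{in}
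\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\uV}{\underline{V}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\co}{\colon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Petri's condition for arbitrary elliptic operators\\
and super-rigidity in dimension four}
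\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The equivariant Brill--Noether theory of Wendl and Doan--Walpuski depends on two hypotheses
  which can fail: Wendl's condition on the symbol, and strong unique continuation.
  This article removes both.
  In a family of real elliptic systems whose zeroth order terms vary freely,
  of any order and in any dimension at least two,
  Petri's condition holds away from a subset of infinite codimension.
  The same is true of the symmetric Petri condition for self-adjoint operators.
  For scalar operators the only obstruction is conjugacy to the adjoint.
  We also settle the remaining case of the super-rigidity problem:
  in dimension four, super-rigidity fails to be generic in every genus $g\geq2$.
\end{abstract}

\section*{Introduction}

Let $D\co\Gamma(E)\to\Gamma(F)$ be a linear elliptic differential operator with formal adjoint $D^\dagger$.
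Pointwise multiplication defines the Petri map
\[
  \varpi\co\ker D\otimes\ker D^\dagger\to\Gamma(E\otimes F^\dagger),
\]
and Petri's condition asks for $\varpi$ to be injective.
On a closed manifold, $\varpi$ is the transpose of the map which assigns to a zeroth order
perturbation of $D$ the induced homomorphism $\ker D\to\coker D$.
Petri's condition therefore implies that the Brill--Noether locus through $D$,
on which the dimension of the kernel is constant, is smooth of the expected codimension.

The condition becomes delicate once $D$ is twisted by local systems or pulled back to covering spaces.
Building on work of Taubes \cite{Tau96a} and Eftekhary \cite{Eft16},
Wendl \cite{Wen23} proved that for real Cauchy--Riemann operators it fails only in infinite codimension.
He deduced the super-rigidity conjecture of Bryan and Pandharipande \cite{BP01}
for symplectic manifolds of dimension at least six and, in dimension four, for curves of genus zero and one.
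Doan and Walpuski \cite{DW20} turned this argument into a theory for general elliptic operators.
Apart from the freedom to vary the zeroth order term, their theory requires
an algebraic property of the symbol, which they call Wendl's condition \cite[Theorem 1.5.13]{DW20},
and strong unique continuation \cite[Proposition 1.5.3]{DW20}.
This leaves three questions:
\begin{enumerate}
\item For which symbols does Petri's condition hold away from infinite codimension?
\item Is unique continuation needed?
\item Is super-rigidity generic in dimension four?
\end{enumerate}

So far, the first question has been approached one operator at a time.
Greilhuber and Kepplinger \cite{GK23} treat the Laplace--Beltrami operator without symmetry,
and Bagherifard \cite{Bag24} studies Wendl's condition for Jacobi operators of minimal surfaces.
The work closest to ours is that of Morozov and Shelukhin \cite{MS26} on scalar self-adjoint operators.
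They verify Wendl's condition for the Laplacian and show that it fails for certain powers of the Laplacian.
They identify this failure and unique continuation as the obstacles to going further.

The present article answers all three questions.
The first two answers apply to real operators of any positive order in any dimension $n\geq2$.
\begin{enumerate}
\item
  No hypothesis on the symbol is needed if the bundles have rank at least two,
  nor, in any rank, for the self-adjoint version of the theory.
  Away from infinite codimension, a scalar operator violates Petri's condition on jets only if
  it is conjugate to its adjoint, and then $\ker\varpi$ consists of the obvious antisymmetric relations
  (Theorem~\ref{Thm_Jet}).
\item
  If the zeroth order term can be varied everywhere, then unique continuation need not be assumed.
  For global solutions it holds away from infinite codimension (Theorem~\ref{Thm_UC}).
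  This yields the equivariant Brill--Noether theorem without either hypothesis (Theorem~\ref{Thm_BN}).
  As a consequence, every self-adjoint elliptic system with a finite symmetry group has
  irreducible eigenspaces after a generic invariant potential is added (Corollary~\ref{Cor_Simple}).
\item
  No.
  A closed symplectic $4$--manifold satisfies generic super-rigidity if and only if no compatible
  almost complex structure admits an immersed simple curve of index zero and genus at least two
  (Theorem~\ref{Thm_Four}).
  Double covers already detect the failure.
\end{enumerate}

Part~\ref{Part_Petri} retains Wendl's basic idea,
which is to differentiate a relation $\varpi(B)=0$ with respect to the zeroth order term.
The difference is that the differentiation takes place in a differential field,
using K\"ahler differentials as in Johnson \cite{Joh69}.
Every algebraic consequence of the relation can then be differentiated as well,
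and this extra information takes care of the symbols which violate Wendl's condition.
The resulting constraints are analyzed with the Fourier transform;
a Fourier transform for polynomials is used for a related purpose in \cite{MS26}.
Part~\ref{Part_Four} is independent of Part~\ref{Part_Petri}.
It rests on the device, familiar from spectral curves, of describing a two-valued section by its square.

\part{Petri's condition}
\label{Part_Petri}

In this part, $M$ is a closed, connected, effective Riemannian orbifold of dimension $n\geq2$,
and $E$ and $F$ are Euclidean vector bundles of rank $r\geq1$ over $M$.
A point is \textbf{regular} if its isotropy group is trivial.
We write $E^\dagger$ for the tensor product of $E^*$ with the bundle of densities,
so that no orientation is required.

\section{Flexible families}

Two settings are treated in parallel.
In the \textbf{general setting}, a \textbf{potential} is a section of $\Hom(E,F)$.
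In the \textbf{self-adjoint setting}, $E=F$, all operators are self-adjoint,
and a potential is a section of $\Sym(E)$.

\begin{definition}
  A \textbf{family} $(D_p)_{p\in\sP}$ consists of a separable, metrizable Banach manifold $\sP$ and
  elliptic differential operators $D_p\co\Gamma(E)\to\Gamma(F)$ of order $k\geq1$
  whose coefficients depend smoothly on $p$ in every $C^\ell$--norm.
  \begin{enumerate}
  \item
    The family is \textbf{jet flexible at $x$} if for every $p\in\sP$, $\ell\in\N$, and potential $A$
    there is a $\hat p\in T_p\sP$ such that the coefficients of $\rd_pD(\hat p)-A$ have
    vanishing $\ell$--jet at $x$.
  \item
    The family is \textbf{totally flexible} if for every $p\in\sP$ the space $\sH_p$ of potentials
    of the form $\rd_pD(\hat p)$ is $C^\infty$--dense in the space of all potentials.
  \end{enumerate}
\end{definition}

Jet flexibility is the flexibility hypothesis of \cite[Theorems 1.5.13 and 1.A.13]{DW20}.
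A totally flexible family is jet flexible at every regular point.

\begin{definition}
  Let $x$ be a regular point and denote by $J_x^\infty D$ the operator induced by $D$ on $\infty$--jets at $x$.
  In the general setting, $D$ satisfies the \textbf{jet Petri condition at $x$} if the multiplication map
  \[
    \varpi\co\ker J_x^\infty D\otimes\ker J_x^\infty D^\dagger\to J_x^\infty(E\otimes F^\dagger)
  \]
  is injective.
  In the self-adjoint setting, the condition is that $\varpi$ be injective on the symmetric tensors
  $S^2\ker J_x^\infty D$.

  If $r=1$, then $D$ is \textbf{conjugate to its adjoint at $x$} if, in local trivializations,
  there is an invertible formal power series $f$ with $J_x^\infty D^\dagger\circ f=f\circ J_x^\infty D$.
\end{definition}

Following \cite[Definition 1.B.1]{DW20}, a subset of $\sP$ has \textbf{codimension at least $c$}
if it lies in the image of a $C^1$ Fredholm map of index at most $-c$ defined on a separable Banach manifold.
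It has \textbf{infinite codimension} if this holds for every $c$.
Both properties are preserved by countable unions.
Subsets of positive codimension are meager by the Sard--Smale theorem.

\begin{theorem}
  \label{Thm_Jet}
  If $(D_p)_{p\in\sP}$ is jet flexible at a regular point $x$,
  then the following hold for every $p$ outside a subset of infinite codimension:
  \begin{enumerate}
  \item
    In the general setting with $r\geq2$, and in the self-adjoint setting with any $r$,
    the operator $D_p$ satisfies the jet Petri condition at $x$.
  \item
    In the general setting with $r=1$, either $D_p$ satisfies the jet Petri condition at $x$,
    or it is conjugate to its adjoint at $x$ and $\ker\varpi$ is spanned by the tensors
    \[
      s\otimes fs'-s'\otimes fs\quad\text{with}\quad s,s'\in\ker J_x^\infty D_p.
    \]
  \end{enumerate}
\end{theorem}

\begin{remark}
  The assumption $n\geq2$ is necessary.
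  The Cauchy kernel of an ordinary differential operator of order $k\geq2$ is a non-zero element of
  $\ker D\otimes\ker D^\dagger$ which vanishes on the diagonal.
\end{remark}

\begin{remark}
  Theorem~\ref{Thm_Jet} cannot be proved by verifying Wendl's condition \cite[Definition 1.5.11]{DW20}.
  For the self-adjoint setting see \cite{MS26}.
  In the general setting, consider the Laplacian on $\R^r$--valued functions and
  $B=\sum_i(x_1e_i\otimes e_i-e_i\otimes x_1e_i)$.
  The condition demands right inverses $R,R^\dagger$ for which
  $A\mapsto\varpi((RA\otimes1+1\otimes R^\dagger A^\dagger)B)$,
  truncated to degree $\ell$, has rank at least $c\ell^n$.
  This map vanishes if $R$ and $R^\dagger$ are the same scalar right inverse.
  For any other choice its image thus consists of sums $h_0+x_1h_1$ with $h_0,h_1$ harmonic,
  and the rank is $O(\ell^{n-1})$.
\end{remark}

Theorem~\ref{Thm_Jet} is the combination of Propositions~\ref{Prop_Generic}, \ref{Prop_Systems},
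and \ref{Prop_Scalar} below.
Every subset of infinite codimension in this article is produced by the next observation.

\begin{lemma}
  \label{Lem_Codim}
  Let $\pi\co\sZ\to\sP$ be a smooth Fredholm map of constant index, with $\sZ$ separable,
  and let $(f_i)$ be a countable collection of smooth functions on $\sZ$.
  Denote by $S$ the set of common zeros of the $f_i$ at which the $\rd f_i$ span an infinite-dimensional space.
  Then $\pi(S)$ has infinite codimension.
\end{lemma}

\begin{proof}
  For every set $I$ of $c$ indices, the points at which $(f_i)_{i\in I}$ vanishes and is a submersion
  form a submanifold of codimension $c$.
  These countably many submanifolds cover $S$, and restricting $\pi$ to them lowers its index by $c$.
\end{proof}

\section{Stable spaces of polynomials}

Denote by $\Mat$ the space of real $r\times r$--matrices, and by $\Mat[v]_m$ the space of
$\Mat$--valued homogeneous polynomials of degree $m$ in $v=(v_1,\ldots,v_n)$.
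A matrix is \textbf{admissible} if it is the value of a potential:
it is arbitrary in the general setting and symmetric in the self-adjoint setting.

Let $\sigma(\xi)$ be a $\Mat$--valued homogeneous polynomial of degree $k\geq 1$ which is invertible for
$\xi\in\R^n\setminus\{0\}$.
In the self-adjoint setting, assume that $\sigma(-\xi)=\sigma(\xi)^T$.
Set $\tau:=\sigma^{-1}$ and $\tau^{(\alpha)}:=\del_\xi^\alpha\tau$.
For a matrix $a$ and a $\Mat$--valued polynomial $b$ define the power series
\begin{equation}
  \label{Eq_T}
  T_{\xi,a}b:=\sum_\alpha\frac1{\alpha!}
  \Bigl(e^{\xi\cdot v}\,\tau^{(\alpha)}(\xi)\,a\,\del^\alpha b(v)
  +\del^\alpha b(v)\,a\,\tau^{(\alpha)}(-\xi)\Bigr).
\end{equation}
We write $O(v^j)$ for power series without terms of degree less than $j$.

\begin{definition}
  \label{Def_Stable}
  Let $m\geq1$.
  A subspace $W\subset\Mat[v]_m$ is \textbf{stable} if
  \[
    T_{\xi,a}b\in W+O(v^{m+1})
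  \]
  for every $b\in W$, every $\xi\in\Q^n\setminus\{0\}$, and every admissible $a$ with rational entries.
  In the self-adjoint setting, we also require $b(-v)=b(v)^T$ for every $b\in W$.
\end{definition}

\begin{prop}
  \label{Prop_Stable}
  A non-zero stable subspace can exist only in the general setting with $r=m=1$.
\end{prop}

The proof translates stability into a property of a fundamental solution.
For $\xi\in i\R^n$ write $\hat u(\xi)=\int e^{-\xi\cdot z}u(z)\,\rd z$ for the Fourier transform.
Denote by $\Theta:=z\cdot\del_z$ the Euler vector field.

\begin{lemma}
  \label{Lem_G}
  There is a $\Mat$--valued tempered distribution $G$ on $\R^n$ with $\hat G=\tau$ away from $0$ such that:
  \begin{enumerate}
  \item $G(-z)=(-1)^kG(z)$ and, in the self-adjoint setting, $G(-z)=G(z)^T$.
  \item $\Theta G-(k-n)G$ is zero or a homogeneous polynomial of degree $k-n$.
  \item On $\R^n\setminus\{0\}$, $G$ is real analytic and not a polynomial.
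  \item If $G$ is rational on $\R^n\setminus\{0\}$, then every irreducible factor of its
    least common denominator in $\R[z]$ has degree at least two.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $G$ be the inverse Fourier transform of any tempered extension of $\tau$.
  The Fourier transforms of $(\Theta-k+n)G$ and $\sigma(\del)G-\delta_0$ are supported at $0$,
  so both are polynomials.
  Adding a polynomial to $G$ achieves (2).
  Taking the real part and averaging over the symmetries achieves (1).
  By elliptic regularity, $G$ is analytic away from $0$.
  If it were a polynomial there, then $\tau$ would be a polynomial; but $\tau$ has negative degree.
  Finally, $G$ is locally bounded away from $0$ and $n\geq2$, so it has no pole along a real hyperplane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Stable}]
  Let $W\neq0$ be stable.
  Stability is a collection of identities which are rational in $\xi$ and linear in $a$.
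  It therefore holds for all admissible $a$ and all non-zero real or imaginary $\xi$.
  Expanding $b(v-z)$ in powers of $z$ shows that, away from $\xi=0$,
  the series \eqref{Eq_T} is the Fourier transform in $z$ of
  $G(z+v)\,a\,b(-z)+b(z+v)\,a\,G(-z)$.
  Up to the factor $j!$, the term of degree $j$ in $v$ of the latter is
  \[
    \Phi_j:=\bigl((v\cdot\del)^jG\bigr)(z)\,a\,b(-z)+\bigl((v\cdot\del)^jb\bigr)(z)\,a\,G(-z).
  \]
  From now on, regard these as analytic functions of $z$ in the connected set $\R^n\setminus\{0\}$.
  For $b\in W$ and admissible $a$, stability implies:
  \begin{itemize}
  \item[(a)] $\Phi_j$ is a polynomial in $z$ for $j<m$.
  \item[(b)] $\phi(\Phi_m)$ is a polynomial in $z$ for every $\phi\in\Mat[v]_m^*$ which annihilates $W$.
  \end{itemize}
  For $u,w\in\R^r$ set $g:=u^TGw$ and $\beta:=u^Tbw$.
  In the general setting, take $a=wu^T$, consider $u^T\Phi_jw$, and set $\varepsilon:=(-1)^{k+m}$.
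  In the self-adjoint setting, take $a=ww^T$, consider $u^T\Phi_ju$, and set $\varepsilon:=1$.
  In either case (a) shows that
  \begin{equation}
    \label{Eq_Component}
    \beta\,(v\cdot\del)^jg+\varepsilon\,g\,(v\cdot\del)^j\beta\quad\text{is a polynomial for }j<m.
  \end{equation}

  \medskip\noindent\textit{Step 1. If $G$ is not rational, then $m=1$.}

  Let $b\in W$ be non-zero.
  For generic $u$ and $w$, $g$ is not rational and $\beta\neq0$.
  By \eqref{Eq_Component} with $j=0$, we have $\varepsilon=-1$; thus $k+m$ is odd.
  Suppose that $m\geq2$.
  Then $\pi_i:=\beta\del_ig-g\del_i\beta$ is a polynomial for every $i$.
  With $\lambda:=(\Theta-k+n)g$,
  \[
    \sum_iz_i\pi_i=(k-n-m)\beta g+\beta\lambda.
  \]
  Since $g$ is not rational, $m=k-n$.
  The polynomial $\lambda$ is then homogeneous of degree $m$ and has parity $(-1)^k$, so it vanishes.
  Hence $\pi_i$ is homogeneous of degree $2m-1$.
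  It is also even, so it vanishes too.
  Therefore $g$ is a constant multiple of $\beta$, which is a contradiction.

  \medskip\noindent\textit{Step 2. If $G$ is rational, then $m=1$.}

  Let $h\in\R[z]$ be an irreducible factor of the denominator of $G$,
  and let $\kappa$ be the field of fractions of $\R[z]/(h)$.
  Write $G=h^{-e}G_0$ with $e\geq1$, where $G_0$ has no pole along $h$ and is non-zero over $\kappa$.
  Let $j\geq0$ be maximal such that $h^j$ divides every element of $W$.
  Choose $b=h^jc\in W$ with $c$ non-zero over $\kappa$.
  Since $\deg h\geq2$, we have $m\geq\max\{2j,1\}\geq j+1$.

  The second summand of $\Phi_{j+1}$ has a pole of order at most $e$ along $h$.
  Consequently, the reduction of $h^{e+1}\Phi_{j+1}$ modulo $h$ is a non-zero constant times
  \begin{equation}
    \label{Eq_Pole}
    \ell(v)^{j+1}\,G_0\,a\,c\quad\text{with}\quad\ell(v):=v\cdot\del h\in\kappa[v]\setminus\{0\}.
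  \end{equation}
  There is a symmetric $a$ with $G_0ac\neq0$ over $\kappa$,
  because the symmetric product of a non-zero row of $G_0$ and a non-zero column of $c$ is non-zero.
  By (a), $j+1=m$.
  By (b), \eqref{Eq_Pole} lies in $W\otimes\kappa$, so $h(v)^j$ divides $\ell(v)^m$ in $\kappa[v]$.
  But $h$ has degree at least two and remains square-free over $\kappa$.
  Hence $j=0$ and $m=1$.

  \medskip\noindent\textit{Step 3. The setting is the general one, and $k$ is even.}

  Choose $b$, $u$, $w$ such that $g$ is not a polynomial and the linear form $\beta$ is non-zero.
  If $\varepsilon=1$, then $\beta g$ is a polynomial.
  It vanishes on $\ker\beta\setminus\{0\}$, so it is divisible by $\beta$, and $g$ is a polynomial.
  This contradiction shows that $\varepsilon=-1$.

  \medskip\noindent\textit{Step 4. The rank $r$ is one.}

  Choose $v_0\in\R^n$ such that $W(v_0):=\{b(v_0):b\in W\}\neq0$, and a non-zero $\xi\perp v_0$.
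  The linear term of $T_{\xi,a}b$ takes the value $\tau(\xi)ab(v_0)+b(v_0)a\tau(\xi)$ at $v_0$.
  Hence the subspace $\sigma(\xi)W(v_0)$ is preserved by $X\mapsto Y\circ X:=YX+XY$ for every $Y\in\Mat$.
  It is then also preserved by $X\mapsto2YXY=Y\circ(Y\circ X)-Y^2\circ X$.
  For $Y=wu^T$ we have $YXY=(u^TXw)Y$, so the subspace contains a dense set of matrices of rank one.
  Therefore $W(v_0)=\Mat$.

  Label matrix entries by single letters $\lambda,\mu,\nu$, and write $\equiv$ for equality modulo polynomials.
  By (a), $baG\equiv Gab$ for every $a$; that is, $b_\lambda G_\mu\equiv b_\mu G_\lambda$.
  For $b,b'\in W$ it follows that
  \[
    b_\lambda b'_\mu G_\nu\equiv b_\lambda b'_\nu G_\mu\equiv b_\mu b'_\nu G_\lambda\equiv b_\mu b'_\lambda G_\nu.
  \]
  Thus the $2\times2$--minors of the array $(b_\lambda)_{b\in W,\lambda}$ belong to the ideal
  $I:=\{q\in\R[z]:qG\equiv0\}$.
  If $r\geq2$, then $\dim W(v_0)\geq4$, and the array has a $3\times3$--submatrix $X$ with
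  $X_{11}\det X\neq0$.
  This product equals the determinant of $(X_{11}X_{ij}-X_{i1}X_{1j})_{i,j=2,3}$, so it lies in $I^2$.
  Hence $G$ is rational and $I$ is generated by its least common denominator $q$.
  By Lemma~\ref{Lem_G}, $q$ has degree at least two and no linear factor.
  Therefore $q^2$ divides the cubic $\det X$, which is impossible.
\end{proof}

\section{Transcendental potentials}
\label{Sec_Transcendental}

Fix a regular point, orthonormal frames near it, and coordinates $x_1,\ldots,x_n$ centered at it
in which the Riemannian density is standard.
Set $\sO:=\R[[x_1,\ldots,x_n]]$ and denote its field of fractions by $L$.
In this section and the next, $D$ stands for the $\infty$--jet of an elliptic operator.
With $s$ a column and $t$ a row,
\[
  Ds=\sum_{|\alpha|\leq k}a_\alpha\del^\alpha s\quad\text{and}\quad
  D^\dagger t=\sum_{|\alpha|\leq k}(-\del)^\alpha(ta_\alpha),\qquad a_\alpha\in\Mat\otimes\,\sO.
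\]
Set $\sigma(\xi):=\sum_{|\alpha|=k}a_\alpha\xi^\alpha$.

\begin{definition}
  Denote by $K\subset L$ the subfield generated over $\Q$ by the entries of the $a_\alpha$ with $\alpha\neq0$
  and all their derivatives.
  Denote by $(y_\iota)$ the entries of $a_0$; in the self-adjoint setting, only those on or above the diagonal.
  We say that $D$ has \textbf{transcendental potential} if the $\del^\beta y_\iota$,
  for all $\iota$ and all multi-indices $\beta$, are algebraically independent over $K$.
\end{definition}

\begin{prop}
  \label{Prop_Generic}
  In a jet flexible family, $D_p$ has transcendental potential for every $p$ outside a subset of infinite codimension.
\end{prop}

\begin{proof}
  Denote by $X_p$ the list of generators of $K$ and by $Y_p$ the list $(\del^\beta y_\iota)$.
  If the potential of $D_p$ is not transcendental, then there is a polynomial $\Pi\in\Z[X,Y]$ with
  $\Pi(X_p,\cdot)\neq0$ and $\Pi(X_p,Y_p)=0$.
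  Choose it so that $\Pi(X_p,\cdot)$ has minimal degree.
  Then the power series $c_{\beta\iota}:=(\del\Pi/\del Y_{\beta\iota})(X_p,Y_p)$ are not all zero.

  The operator $\sL A:=\sum c_{\beta\iota}\del^\beta A_\iota$ on tuples of power series has infinite rank over $\R$.
  Otherwise, the non-zero elements of its image would have bounded order of vanishing,
  and $\sL\circ x_1^N$ would vanish for large $N$.
  But the top order coefficients of $\sL\circ x_1^N$ are $x_1^N$ times those of $\sL$.

  The Taylor coefficients $f_\gamma(q)$ of $\Pi(X_q,Y_q)$ are smooth functions of $q\in\sP$ which vanish at $p$.
  If $\rd_pD(\hat p)$ agrees with $A$ to sufficiently high order,
  then $\rd_pf_\gamma(\hat p)$ is the corresponding Taylor coefficient of $\sL A$.
  By jet flexibility, the $\rd_pf_\gamma$ therefore span an infinite-dimensional space.
  Since $\Z[X,Y]$ is countable, Lemma~\ref{Lem_Codim} finishes the proof.
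\end{proof}

\begin{prop}
  \label{Prop_Systems}
  Assume the general setting with $r\geq2$, or the self-adjoint setting.
  If $D$ has transcendental potential, then it satisfies the jet Petri condition.
\end{prop}

The proof perturbs the potential, formally, by $ae^{\xi\cdot x/\hbar}$.
Let $\xi_1,\ldots,\xi_n,\hbar$ be indeterminates.
Equip the field of Laurent series $\sN:=L(\xi)((\hbar))$ with the commuting operators
$\nabla_j:=\del_j+\xi_j/\hbar$.

\begin{lemma}
  \label{Lem_Derivation}
  Suppose that $D$ has transcendental potential and that $a$ is an admissible matrix with rational entries.
  There is a derivation $\delta\co L\to\sN$ such that
  \[
    \delta|_K=0,\qquad\delta a_0=a,\qquad\text{and}\qquad\delta\circ\del_j=\nabla_j\circ\delta.
  \]
\end{lemma}

\begin{proof}
  The $\nabla_j$ make $\sN$ a left module over the ring of differential operators
  $\sD:=L[\del_1,\ldots,\del_n]$.
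  A non-zero $P\in\sD$ of order $d$ with principal symbol $\sigma_P$ acts as
  $\hbar^{-d}(\sigma_P(\xi)+O(\hbar))$, and a geometric series inverts this.

  We claim that $\sN$ is an injective module.
  Let $\phi\co I\to\sN$ be a homomorphism defined on a left ideal, and let $P\in I$ be non-zero.
  Set $u:=P^{-1}\phi(P)$.
  Since $\sD$ is a Noetherian domain, it satisfies the Ore condition:
  for $Q\in I$ there are $S,S'\in\sD$ with $S\neq0$ and $SQ=S'P$.
  Then $S\phi(Q)=S'Pu=SQu$, so $\phi(Q)=Qu$.
  The claim follows from Baer's criterion.

  As $\del_jK\subset K$, the space of K\"ahler differentials $\Omega_{L/K}$ is a $\sD$--module with
  $\del_j(f\,\rd g)=(\del_jf)\,\rd g+f\,\rd\del_jg$; see \cite{Joh69}.
  In characteristic zero, algebraically independent elements have linearly independent differentials.
  Hence the $\rd y_\iota$ form a basis of a free $\sD$--submodule.
  By injectivity, there is a $\sD$--linear map $\Omega_{L/K}\to\sN$ with $\rd y_\iota\mapsto a_\iota$.
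  Define $\delta$ as its composition with $\rd$.
  In the self-adjoint setting, $a_0-a_0^T$ has entries in $K$, so $\delta a_0=a$ holds below the diagonal as well.
\end{proof}

For $\xi\in\Q^n\setminus\{0\}$, $\det\sigma(\xi)$ is a unit of $\sO$.
For rational $a$, the coefficients of $T_{\xi,a}$ thus lie in $K\cap\sO$.
In particular, Definition~\ref{Def_Stable} makes sense for $K$--linear spaces of matrix polynomials
with coefficients in $K$.

\begin{lemma}
  \label{Lem_StableK}
  Proposition~\ref{Prop_Stable} also holds over $K$.
\end{lemma}

\begin{proof}
  Let $W\neq0$ be stable over $K$.
  Let $W_\sO\neq0$ consist of those elements of the $L$--span of $W$ whose coefficients lie in $\sO$.
  For a non-zero $b=\sum_\beta x^\beta b_\beta\in W_\sO$, let $\ini(b)\in\Mat[v]_m$ be the first non-zero $b_\beta$
  in the graded lexicographic order.
  Denote by $T^0_{\xi,a}$ the value of $T_{\xi,a}$ at $x=0$.
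  The coefficient of the corresponding $x^\beta$ in $T_{\xi,a}b$ is $T^0_{\xi,a}\ini(b)$,
  and all earlier coefficients vanish.
  Hence the real span of all $\ini(b)$ is non-zero and stable for the elliptic symbol $\sigma|_{x=0}$.
\end{proof}

For a vector $b\in L^N$, its \textbf{$K$--hull} is the common kernel in $K^N$ of all linear forms
with coefficients in $K$ which annihilate $b$.
Its $L$--span contains $b$, as one sees by expanding $b$ in a basis of $L$ over $K$.

\begin{proof}[Proof of Proposition~\ref{Prop_Systems}]
  Suppose that $\sum_is_i\otimes t_i\in\ker\varpi$ is non-zero, and symmetric in the self-adjoint setting.
  For $f\in\sN$ set $f(x+v):=\sum_\alpha\del^\alpha f\,v^\alpha/\alpha!$.
  The multiplication map $\R[[x]]\otimes\R[[y]]\to\R[[x,y]]$ is injective, so
  \[
    B:=\sum_is_i(x+v)\,t_i(x)\neq0.
  \]
  Write $B=b+O(v^{m+1})$ with $b\neq0$ homogeneous of degree $m$ in $v$.
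  The relation $\sum s_it_i=0$ means that $m\geq1$.
  In the self-adjoint setting, symmetry gives $b(-v)=b(v)^T$.

  Let $\delta$ be as in Lemma~\ref{Lem_Derivation}, applied coefficientwise.
  Since $\delta\del^\alpha=\nabla^\alpha\delta$,
  \[
    \delta B=e^{\xi\cdot v/\hbar}P+Q\quad\text{with}\quad
    P:=\sum_i(\delta s_i)(x+v)\,t_i\quad\text{and}\quad Q:=\sum_is_i(x+v)\,\delta t_i.
  \]
  The operators $\del^{(1)}:=\del_v$ and $\del^{(2)}:=\del_x-\del_v$ differentiate the first and the second
  factor of a product $f(x+v)g(x)$, respectively.
  Applying $\delta$ to $Ds_i=0$ and $D^\dagger t_i=0$ therefore gives
  \begin{equation}
    \label{Eq_PQ}
    \sum_\alpha a_\alpha(x+v)\bigl(\del^{(1)}+\xi/\hbar\bigr)^\alpha P=-aB,\qquad
    \sum_\alpha\bigl(-\del^{(2)}-\xi/\hbar\bigr)^\alpha(Qa_\alpha)=-Ba.
  \end{equation}
  Substitute $\hbar v$ for $v$.
  This turns $P$ and $Q$ into Laurent series in $\hbar$ whose coefficients are polynomials in $v$,
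  and $B$ into $\hbar^m(b+O(\hbar))$.
  The operators in \eqref{Eq_PQ} become $\hbar^{-k}(\sigma(\xi+\del_v)+O(\hbar))$ and
  $\hbar^{-k}(\sigma(-\xi+\del_v)+O(\hbar))$, with the matrices acting on the left and on the right, respectively.
  On polynomials, $\sigma(\pm\xi+\del_v)$ is invertible, with inverse
  $\tau(\pm\xi+\del_v):=\sum_\alpha\tau^{(\alpha)}(\pm\xi)\del_v^\alpha/\alpha!$.
  This determines the leading terms of $P$ and $Q$, and comparison with \eqref{Eq_T} yields
  \begin{equation}
    \label{Eq_DeltaB}
    (\delta B)(\hbar v)=-\hbar^{k+m}\bigl(T_{\xi,a}b+O(\hbar)\bigr).
  \end{equation}

  Denote by $T^j$ the component of $T_{\xi,a}$ of degree $j$ in $v$.
  Since $\delta B=\delta b+O(v^{m+1})$, \eqref{Eq_DeltaB} implies that
  \[
    T^jb=0\ \text{ for }j<m\qquad\text{and}\qquad\delta b=-\hbar^k\bigl(T^mb+O(\hbar)\bigr).
  \]
  Let $\phi$ be a linear form with coefficients in $K$ such that $\phi(b)=0$.
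  Then $\phi(\delta b)=0$, hence $\phi(T^mb)=0$.
  Now specialize $\xi$ to a point of $\Q^n\setminus\{0\}$.
  The maps $T^j$ for $j<m$ and $\phi\circ T^m$ have coefficients in $K$ and annihilate $b$,
  so they annihilate its $K$--hull $W$.
  In the self-adjoint setting, the same applies to $b\mapsto b(-v)-b(v)^T$.
  Therefore $W$ is non-zero and stable, contradicting Lemma~\ref{Lem_StableK}.
\end{proof}

\section{Scalar operators}

\begin{prop}
  \label{Prop_Scalar}
  Assume the general setting with $r=1$.
  If $D$ has transcendental potential and $\ker\varpi\neq0$,
  then there is a unit $f\in\sO$ with $D^\dagger\circ f=f\circ D$,
  and $\ker\varpi$ is spanned by the tensors $s\otimes fs'-s'\otimes fs$ with $s,s'\in\ker D$.
\end{prop}

Here are the preparations for the proof.
Since $\sigma|_{x=0}$ has no zero on the connected set $\R^n\setminus\{0\}$, the order $k$ is even.
Thus $D$ and $D':=D^\dagger$ have the same principal symbol, and the coefficients of $D'-D$ lie in $K$.
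The polynomials $\del_{\xi_j}\sigma|_{x=0}$ are linearly independent over $\R$,
because $\zeta\cdot\del_\xi\sigma=0$ forces $\sigma(\zeta)=0$.
Hence the $\del_{\xi_j}\sigma$ are linearly independent over $L$.

Let $\sum s_i\otimes t_i\in\ker\varpi$ be non-zero.
Retain the notation of the preceding proof, with $a=1$ and $T:=T_{\xi,1}$.
That proof shows that the $K$--hull $W$ of $b$ is stable, so $m=1$ by Lemma~\ref{Lem_StableK}.
For a linear form $\beta$,
\begin{equation}
  \label{Eq_T1}
  T^1\beta=2\tau\beta+\bigl(\beta(\del_\xi)\tau\bigr)\,\xi\cdot v.
\end{equation}
If $\beta\neq0$, then $\beta(\del_\xi)\tau\neq0$.
Therefore $W$ contains $\xi\cdot v$ for a Zariski dense set of $\xi\in\Q^n$, and $W=K[v]_1$.

Set $B':=\sum_it_i(x+v)s_i(x)$.
Set $D_1:=\sum a_\alpha(x+v)(\del^{(1)})^\alpha$ and $D_2:=\sum a_\alpha(x)(\del^{(2)})^\alpha$,
and define $D_1'$ and $D_2'$ from $D'$ in the same way.
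For $\chi\in K[[v]]$ with constant term $1$ define
\[
  C:=B'+\chi B,\qquad R_1:=D_1'\circ\chi-\chi\circ D_1,\qquad R_2:=D_2\circ\chi-\chi\circ D_2'.
\]
The terms of order $k$ and the potential cancel, so
$R_j=\sum_{|\alpha|<k}R_{j,\alpha}(\del^{(j)})^\alpha$ with $R_{j,\alpha}\in K[[v]]$.
Call $\chi$ \textbf{accurate to order $w$} if
\[
  C=O(v^{w+1})\quad\text{and}\quad R_{j,\alpha}=O(v^{w-k+|\alpha|})\ \text{ for all }j,\alpha.
\]
The constant $\chi=1$ is accurate to order one,
since the linear term of $B+B'$ is the derivative of $\sum s_it_i=0$.

\begin{lemma}
  \label{Lem_Improve}
  If $\chi$ is accurate to order $w\geq1$,
  then there is a $\psi\in K[v]_w$ such that $\chi-\psi$ is accurate to order $w+1$.
\end{lemma}

\begin{proof}
  Let $c$ be the term of degree $w+1$ of $C$.
  Let $\rho_j(v,\xi)$ be the sum over $\alpha$ of $\xi^\alpha$ times the term of degree $w-k+|\alpha|$
  of $R_{j,\alpha}$.
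  It has degree less than $w$ in $v$ and less than $k$ in $\xi$.

  \medskip\noindent\textit{Step 1. Computation of $\delta C$.}

  Write $\delta B'=e^{\xi\cdot v/\hbar}P'+Q'$ as before.
  Indicate by a superscript $\hbar$ that $\del^{(j)}$ is replaced with $\del^{(j)}+\xi/\hbar$.
  By \eqref{Eq_PQ} and its analogue for $B'$,
  \[
    (D_1')^\hbar(P'+\chi P)=-C+R_1^\hbar P\quad\text{and}\quad
    D_2^\hbar(Q'+\chi Q)=-C+R_2^\hbar Q.
  \]
  Substituting $\hbar v$ for $v$ and comparing leading terms, as for \eqref{Eq_DeltaB}, gives
  \begin{equation}
    \label{Eq_DeltaC}
    (\delta C)(\hbar v)=-\hbar^{k+w+1}\bigl(Tc+Sb+O(\hbar)\bigr),
  \end{equation}
  where, with $\xi_\pm:=\xi\pm\del_v$ and the powers of $v$ in $\rho_j$ placed on the left,
  \[
    S:=e^{\xi\cdot v}\,\tau(\xi_+)\rho_1(v,\xi_+)\tau(\xi_+)+\tau(\xi_-)\rho_2(v,\xi_-)\tau(\xi_-).
  \]
  Moving all powers of $v$ to the left turns the two triple products into $\eta_1(v,\xi_+)$ and $\eta_2(v,\xi_-)$, with
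  \[
    \eta_j(v,\xi):=\sum_\alpha\frac{(\pm1)^{|\alpha|}}{\alpha!}\,
    \tau^{(\alpha)}(\xi)\,\del_v^\alpha\rho_j(v,\xi)\,\tau(\xi).
  \]
  Each $\eta_j$ is a polynomial of degree less than $w$ in $v$.
  Its coefficients lie in $K[\xi,1/\sigma]$ and are homogeneous of negative degree in $\xi$.
  Inspection of the terms of top degree in $v$ shows that $\eta_j=0$ implies $\rho_j=0$.
  Furthermore,
  \begin{equation}
    \label{Eq_S}
    Sv_i=\del_{\xi_i}\bigl(e^{\xi\cdot v}\eta_1-\eta_2\bigr)+v_i\eta_2.
  \end{equation}

  \medskip\noindent\textit{Step 2. There is a $\psi\in K[v]_w$ with $c=\psi b$.}

  Let $\sW\subset K[v]_1\oplus K[v]_{w+1}$ be the $K$--hull of $(b,c)$.
  The argument at the end of Section~\ref{Sec_Transcendental}, applied to \eqref{Eq_DeltaB} and \eqref{Eq_DeltaC},
  shows that for $(\beta,\gamma)\in\sW$ and $\xi\in\Q^n\setminus\{0\}$
  \begin{equation}
    \label{Eq_Pair}
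    T\gamma+S\beta=\gamma'+O(v^{w+2})\quad\text{with}\quad(T^1\beta,\gamma')\in\sW.
  \end{equation}
  In particular, $\{\gamma:(0,\gamma)\in\sW\}$ is stable of degree $w+1\geq2$, so it vanishes.
  As $\sW$ projects onto $W=K[v]_1$, it is the graph of a linear map $\Psi\co K[v]_1\to K[v]_{w+1}$.

  Modulo $\xi\cdot v$, the series $S\beta$ is a polynomial of degree at most $w$.
  Hence $\gamma'\equiv2\tau\gamma$ modulo $\xi\cdot v$.
  On the other hand, \eqref{Eq_T1} gives
  $\gamma'=\Psi(T^1\beta)=2\tau\gamma+(\beta(\del_\xi)\tau)\Psi(\xi\cdot v)$.
  Thus $\xi\cdot v$ divides $\sum_i\xi_i\Psi(v_i)$ for a Zariski dense set of $\xi$.
  Since $\xi\cdot v$ is irreducible in $K[\xi,v]$, it divides $\sum_i\xi_i\Psi(v_i)$ in this ring.
  The quotient $\psi$ has degree zero in $\xi$, so $\Psi$ is multiplication by $\psi$.

  \medskip\noindent\textit{Step 3. Conclusion.}

  Replace $\chi$ with $\chi-\psi$.
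  It remains accurate to order $w$, and now $c=0$.
  It suffices to show that the new $\rho_1$ and $\rho_2$ vanish.
  Now $\sW=K[v]_1\oplus0$, so \eqref{Eq_Pair} gives $Sv_i=O(v^{w+2})$ identically in $\xi$.
  By \eqref{Eq_S},
  \[
    (v_1\del_{\xi_2}-v_2\del_{\xi_1})\eta_2=\del_{\xi_2}Sv_1-\del_{\xi_1}Sv_2=O(v^{w+2}).
  \]
  The left-hand side has degree at most $w$ in $v$, so it vanishes.
  Let $v\in\Q^n$ with $\zeta:=(-v_2,v_1,0,\ldots,0)\neq0$.
  The rational function $t\mapsto\eta_2(v,\xi+t\zeta)$ is constant.
  It also has negative degree, because $\sigma(\zeta)\neq0$.
  Therefore $\eta_2=0$.
  Now \eqref{Eq_S} says that $\del_{\xi_i}(e^{\xi\cdot v}\eta_1)=O(v^{w+2})$ for every $i$.
  If $\eta_1$ were non-zero, its term of lowest degree in $v$ would be independent of $\xi$;
  but it has negative degree in $\xi$.
  Hence $\eta_1=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Scalar}]
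  Iterating Lemma~\ref{Lem_Improve} produces a unit $\chi\in K[[v]]$ with $B'=-\chi B$ and $R_1=0$.
  The terms of order $k-1$ in the latter identity read
  \[
    \sum_j\chi^{-1}\del_{v_j}\chi\cdot\del_{\xi_j}\sigma(x+v,\xi)=\kappa(x+v,\xi),
  \]
  with $\kappa$ denoting the part of order $k-1$ of the symbol of $D-D'$.
  The $\del_{\xi_j}\sigma$ are linearly independent at $x=0$.
  By Cramer's rule, $\chi^{-1}\del_{v_j}\chi=\theta_j(x+v)$ with $\theta_j\in\sO$ depending only on $D$.
  It follows that $\sum\theta_j\rd x_j$ is closed, hence equal to $f^{-1}\rd f$ for a unique $f\in\sO$ with $f(0)=1$.
  Thus $\chi=f(x+v)/f(x)$, and $R_1=0$ becomes $D^\dagger\circ f=f\circ D$.

  Write $t_i=fs_i'$ with $s_i'\in\ker D$.
  The identity $B'=-\chi B$ says that $\sum s_i\otimes s_i'$ is antisymmetric.
  Conversely, every tensor $s\otimes fs'-s'\otimes fs$ lies in $\ker\varpi$.
\end{proof}

This completes the proof of Theorem~\ref{Thm_Jet}.

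\section{Unique continuation}

Elliptic operators with smooth coefficients can have compactly supported solutions \cite{Pli61},
and jets outside the support do not see these.
This section shows that such behavior is confined to infinite codimension.

\begin{situation}
  \label{Sit}
  Let $(D_p)_{p\in\sP}$ be a totally flexible family, in either setting.
  In the general setting with $r=1$, assume also that for every $p$ the set of regular points
  at which $D_p$ is conjugate to its adjoint has empty interior.
\end{situation}

For a chart $U$ consisting of regular points, Propositions~\ref{Prop_Generic}, \ref{Prop_Systems},
and \ref{Prop_Scalar} apply to the family of jets $J_x^\infty D_p$ parametrized by $(p,x)\in\sP\times U$.
The projection to $\sP$ is Fredholm.
Therefore, every $p$ outside a subset of infinite codimension is \textbf{good},
meaning that $D_p$ satisfies the jet Petri condition at a dense set of regular points.

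\begin{lemma}
  \label{Lem_Wronski}
  Let $f_1,\ldots,f_\rho$ be smooth vector-valued functions on a connected open set $O\subset\R^n$.
  Denote by $N_y\subset\R^\rho$ the space of linear relations between their $\infty$--jets at $y$.
  The function $y\mapsto\dim N_y$ is upper semi-continuous.
  If it is constant, then $N_y$ is independent of $y$.
\end{lemma}

\begin{proof}
  Denote by $N_y^\ell\supset N_y$ the space of relations between the $\ell$--jets.
  Given $y_0$, choose $\ell$ with $N^\ell_{y_0}=N_{y_0}$.
  Near $y_0$ we have $\dim N_y\leq\dim N^\ell_y\leq\dim N_{y_0}$.
  If the dimension is constant, then $N=N^\ell$ is a smooth vector bundle near $y_0$.
  A section $c$ satisfies $\sum c_\nu\del^\alpha f_\nu=0$ for every $\alpha$.
  Differentiating shows that each $\del_jc$ is again a section, so $N$ is locally constant.
\end{proof}

Let $\uV$ be a Euclidean local system on $M$ and denote by $D^{\uV}$ the twist of $D$ by $\uV$.
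Let $s\in\ker D^{\uV}$.
In a uniformizing chart, trivialize $\uV$ by parallel sections, with fiber $V$.
Every $\lambda\in V^*$ then defines a local solution $\lambda(s)$ of $D$.
Set
\[
  N_x(s):=\{\lambda\in V^*:\lambda(s)\text{ vanishes to infinite order at }x\}.
\]

\begin{theorem}
  \label{Thm_UC}
  Assume Situation~\ref{Sit} and let $\uV$ be a Euclidean local system.
  For every $p$ outside a subset of infinite codimension and every $s\in\ker D_p^{\uV}$,
  the spaces $N_x(s)$ form a parallel subbundle of $\uV^*$.
  In particular, if $s$ vanishes to infinite order at some point, then $s=0$.
\end{theorem}

The proof uses the following description of the singularity of a solution with a point source.
Let $\mu(\xi)$ be a vector-valued polynomial of degree at most $N>k-n$, with part $\mu_N$ of degree $N$.
If $D^\dagger u=\mu(\del)\delta_{x_0}$ near $x_0$, then
\begin{equation}
  \label{Eq_Asymptotics}
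  u(x_0+z)=u_\infty(z)+o(|z|^{k-n-N})\quad\text{with}\quad\hat u_\infty=(\sigma^\dagger)^{-1}\mu_N.
\end{equation}
Here $\sigma^\dagger$ is the principal symbol of $D^\dagger$ at $x_0$.
The distribution $u_\infty$ is homogeneous of degree $k-n-N$ and analytic away from $0$.
This is the leading term in the expansion of the kernel of a classical pseudo-differential operator
\cite[Chapter 7, Section 2]{Tay11}, applied to the composition of a parametrix of $D^\dagger$ with $\mu(\del)$.

\begin{proof}[Proof of Theorem~\ref{Thm_UC}]
  Suppose that $p$ is good and that the assertion fails for $s\in\ker D_p^{\uV}$.
  By Lemma~\ref{Lem_Wronski}, the open set $\Omega$ on which $\dim N_x(s)$ is minimal is not all of $M$.
  From a fixed countable atlas choose a chart which contains a boundary point of $\Omega$.
  It consists of a ball $U\subset\R^n$ and a finite group $H\subset\mathrm{O}(n)$.
  Lift everything to $U$.
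  There is an open ball $O\subset\Omega$ with closure in $U$ and a point $x_0\in\del O\setminus\Omega$.
  On $O$, the space $N_x(s)$ is a constant $N_O$.
  Since $\dim N_{x_0}(s)>\dim N_O$, we can choose $\lambda\in N_{x_0}(s)\setminus N_O$.

  \medskip\noindent\textit{Step 1. Reduction to a statement about the linearization.}

  Cover $\sP$ by countably many open sets $\sU$, for each of which there is a finite-dimensional space $C$
  of smooth sections which surjects onto $\coker D_q^{\uV}$ for every $q\in\sU$.
  Then $\sK:=\{(q,s'):q\in\sU,\ D_q^{\uV}s'\in C\}$ is a vector bundle of finite rank over $\sU$.
  By elliptic regularity and the implicit function theorem in each Sobolev space, the components of
  \[
    (q,s',x,\lambda')\mapsto\del^\alpha\lambda'(s')(x)
  \]
  are smooth functions on $\sZ:=\sK\times U\times V^*$.
  They vanish at $(p,s,x_0,\lambda)$.
  By Lemma~\ref{Lem_Codim}, it suffices to show that their differentials at this point span
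  an infinite-dimensional space.
  Suppose that they do not.

  Let $\sG$ be the Green operator of $D_p^{\uV}$.
  The condition $As\in\im D_p^{\uV}$ has finite codimension in $\sH_p$.
  If it holds and $A=\rd_pD(\hat p)$, then $(\hat p,-\sG(As),0,0)$ is tangent to $\sZ$.
  Hence the map $A\mapsto J^\infty_{x_0}\lambda(\sG(As))$ has finite rank on $\sH_p$.
  Among the $E^\dagger$--valued distributions on $U$ supported at $x_0$,
  let $\sM$ consist of those which annihilate the image of this map and also $\lambda(\ker D_p^{\uV})$.
  The subspace $\sM$ has finite codimension.

  \medskip\noindent\textit{Step 2. Every $\mu\in\sM$ produces a singular solution which is bounded on $O$.}

  Define a distributional section $u$ of $F^\dagger\otimes\uV^*$ by
  $\langle u,f\rangle:=\langle\mu,\lambda(\sG f)\rangle$.
  Then $\langle u,D_p^{\uV}s'\rangle=\langle\mu,\lambda(s')\rangle$ for every $s'$.
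  Moreover, $\langle u,As\rangle=0$ for every potential $A$, because $\sH_p$ is dense.

  Choose a basis $(\lambda^\nu)$ of $V^*$ such that $\lambda^1=\lambda$ and the $\lambda^\nu$ with $\nu>\rho$ span $N_O$.
  On $U$, write $s^\nu:=\lambda^\nu(s)$ and $u=\sum u_\nu\otimes\lambda^\nu$.
  We have $D_p^\dagger u=\sum_{\gamma\in H}\gamma(\mu\otimes\lambda)$.
  With $H_0$ denoting the stabilizer of $x_0$, it follows that near $x_0$
  \begin{equation}
    \label{Eq_Source}
    D_p^\dagger u_1=\sum_{\gamma\in H_0}c_\gamma\,\gamma\mu.
  \end{equation}
  The constants $c_\gamma$ are independent of $\mu$, and $c_1=1$.

  The orbit of $x_0$ does not meet $O$, so the $u_\nu$ are smooth solutions of $D_p^\dagger$ on $O$.
  The jets of $s^1,\ldots,s^\rho$ are linearly independent at every point of $O$, and the other $s^\nu$ vanish on $O$.
  In the general setting, $\langle u,As\rangle=0$ gives $\sum_{\nu\leq\rho}s^\nu\otimes u_\nu=0$ pointwise on $O$.
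  Since $p$ is good, $u_1$ vanishes on a dense subset of $O$, hence on $O$.

  In the self-adjoint setting, only the symmetric part of this sum vanishes.
  At a dense set of points, the jet Petri condition shows that the corresponding symmetric tensor of jets is zero.
  Contract it with a linear form which is $1$ on the jet of $s^1$ and $0$ on the jets of $s^2,\ldots,s^\rho$.
  This shows that the jet of $u_1$ lies in the span of the jets of the $s^\nu$.
  By semi-continuity, the space of relations between the jets of $s^1,\ldots,s^\rho,u_1$ has dimension one
  throughout $O$.
  By Lemma~\ref{Lem_Wronski}, $u_1$ is a constant linear combination of the $s^\nu$ on $O$.
  In both settings, $u_1$ is bounded on $O$.

  \medskip\noindent\textit{Step 3. The contradiction.}

  Identify distributions supported at $x_0$ with polynomials in $\xi$.
  Since $\sM$ has finite codimension, there is an $N_0>k-n$ such that every homogeneous polynomial $\mu_N$
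  of degree $N\geq N_0$ is the top part of an element of $\sM$.
  The part of degree $N$ of the right-hand side of \eqref{Eq_Source} is $c\mu_N$,
  where $c:=\sum c_\gamma\gamma$ and $H_0$ acts linearly on $\xi$ and on $E^\dagger_{x_0}$.
  By Step 2, the leading term $u_\infty$ of $u_1$ in \eqref{Eq_Asymptotics} vanishes on an open half-space.
  By analyticity it is supported at $0$, so $(\sigma^\dagger)^{-1}c\mu_N$ is a polynomial.
  By linearity,
  \begin{equation}
    \label{Eq_Image}
    (c\mu)(\xi)\in\im\sigma^\dagger(\xi)\quad\text{for every }\xi\in\CC^n
  \end{equation}
  and every complex polynomial $\mu$ without terms of degree less than $N_0$.

  By ellipticity and since $n\geq2$, no component of the hypersurface $\{\det\sigma^\dagger=0\}\subset\CC^n$
  lies in a proper subspace defined over $\R$.
  This hypersurface therefore contains a point $\xi_0\neq0$ with trivial stabilizer in $H_0$.
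  By interpolation, there is a $\mu$ as above which vanishes on $H_0\xi_0\setminus\{\xi_0\}$ and satisfies
  $\mu(\xi_0)\notin\im\sigma^\dagger(\xi_0)$.
  Since $(c\mu)(\xi_0)=\mu(\xi_0)$, this contradicts \eqref{Eq_Image}.
\end{proof}

\section{Equivariant Brill--Noether loci}

Let $\fV=(\uV_\alpha)$ be a finite collection of pairwise non-isomorphic, irreducible Euclidean local systems.
Denote by $\bK_\alpha$ the division algebra of parallel endomorphisms of $\uV_\alpha$
and by $k_\alpha$ its real dimension.
For $p\in\sP$ set
\[
  d_\alpha:=\dim_{\bK_\alpha}\ker D_p^{\uV_\alpha}\quad\text{and}\quad
  e_\alpha:=\dim_{\bK_\alpha}\coker D_p^{\uV_\alpha}.
\]
The \textbf{$\fV$--equivariant Brill--Noether loci} are the level sets of $p\mapsto(d_\alpha,e_\alpha)_\alpha$.
The operator $D_p$ satisfies the \textbf{$\fV$--equivariant Petri condition} in an open set $U$ if the map
\begin{equation}
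  \label{Eq_EquivariantPetri}
  \bigoplus_\alpha\ker D_p^{\uV_\alpha}\otimes_{\bK_\alpha^{\mathrm{op}}}\ker D_p^{\dagger,\uV_\alpha^*}
  \to\Gamma(U,E\otimes F^\dagger),
\end{equation}
given by multiplication and the pairing of $\uV_\alpha$ with $\uV_\alpha^*$, is injective.
In the self-adjoint setting, this is to be replaced by the map
$\bigoplus_\alpha S^2_{\bK_\alpha}\ker D_p^{\uV_\alpha}\to\Gamma(U,S^2E)$.
These definitions are taken from \cite[Sections 1.3 and 1.A]{DW20}.

\begin{theorem}
  \label{Thm_BN}
  Assume Situation~\ref{Sit}.
  For every $p$ outside a subset of infinite codimension:
  \begin{enumerate}
  \item
    $D_p$ satisfies the $\fV$--equivariant Petri condition in every non-empty open subset of $M$.
  \item
    Near $p$, the $\fV$--equivariant Brill--Noether locus through $p$ is a submanifold of codimension
    \[
      \sum_\alpha k_\alpha d_\alpha e_\alpha\qquad\text{or}\qquad
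      \sum_\alpha\Bigl(d_\alpha+k_\alpha\binom{d_\alpha}2\Bigr)
    \]
    in the general or the self-adjoint setting, respectively.
  \end{enumerate}
\end{theorem}

\begin{proof}
  The adjoint family also satisfies Situation~\ref{Sit}.
  Let $p$ be good and such that the conclusion of Theorem~\ref{Thm_UC} holds for $D_p$ and $D_p^\dagger$,
  twisted by any of the countably many finite direct sums of the $\uV_\alpha$ and their duals.
  Assemble $\bK_\alpha$--bases of the spaces $\ker D_p^{\uV_\alpha}$ into a single element
  \[
    s\in\ker D_p^{\uV}\quad\text{with}\quad\uV:=\bigoplus_\alpha\uV_\alpha^{\oplus d_\alpha}.
  \]
  If the parallel subbundle $N(s)$ were non-zero, then some non-zero parallel map $\uV\to\uV_\alpha$ would annihilate $s$.
  By Schur's lemma, this would be a $\bK_\alpha$--linear relation between basis elements.
  Hence the local components $s^\nu$ of $s$ have linearly independent $\infty$--jets at every point.

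  Choose $y\in U$ at which the jet Petri condition holds.
  In the general setting, the bases identify \eqref{Eq_EquivariantPetri} with the map
  $t\mapsto\sum_\nu s^\nu\otimes t_\nu$ on $\ker D_p^{\dagger,\uV^*}$.
  If $t$ is in its kernel, then $t$ vanishes to infinite order at $y$, so $t=0$.
  In the self-adjoint setting, the domain is identified with the space of parallel symmetric endomorphisms $c$
  of $\uV$, and the map with $c\mapsto\sum c_{\nu\nu'}s^\nu\otimes s^{\nu'}$.
  The jet Petri condition at $y$ shows that this is injective.
  This proves (1).

  By Lyapunov--Schmidt reduction \cite[Lemma 1.1.4, Theorems 1.3.5 and 1.A.3]{DW20},
  the Brill--Noether locus near $p$ is the zero set of a smooth map to
  \[
    \bigoplus_\alpha\Hom_{\bK_\alpha}\bigl(\ker D_p^{\uV_\alpha},\coker D_p^{\uV_\alpha}\bigr)
    \qquad\text{or}\qquad
    \bigoplus_\alpha\Sym_{\bK_\alpha}\bigl(\ker D_p^{\uV_\alpha}\bigr).
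  \]
  Its derivative sends $\hat p$ to the homomorphisms induced by $\rd_pD(\hat p)$.
  The dual of the target is the domain of the equivariant Petri map.
  If an element annihilates the image of the derivative,
  then its image under the Petri map pairs to zero with every $A\in\sH_p$.
  By density and (1), the element is zero.
  The derivative is therefore surjective, and the codimension is the dimension of the target.
\end{proof}

The next result was proved in \cite[Section 1.2]{MS26} for scalar operators which satisfy
Wendl's condition and strong unique continuation.

\begin{cor}
  \label{Cor_Simple}
  Let a finite group $H$ act effectively and isometrically on a closed, connected Riemannian manifold $X$
  of dimension at least two, and let $E$ be an $H$--equivariant Euclidean vector bundle over $X$.
  Let $D$ be an $H$--equivariant self-adjoint elliptic operator of positive order on $E$.
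  For $A$ in a comeager subset of $\Gamma(\Sym(E))^H$,
  every eigenspace of $D+A$ is an irreducible real representation of $H$.
\end{cor}

\begin{proof}
  By continuity of spectral projections, irreducibility of the eigenspaces with eigenvalue in a given
  compact interval is an open condition.
  It thus suffices to prove density near a given potential $A_0$.
  Choose invariant potentials $A_1,A_2,\ldots$ with $C^\infty$--dense span and $\|A_j\|_{C^j}\leq1$.
  On the orbifold $X/H$, the operators
  \[
    D+A_0+\sum_{j\geq1}c_jA_j-\lambda,\qquad(c,\lambda)\in\ell^1\times\R,
  \]
  form a totally flexible self-adjoint family.
  Let $\fV$ correspond to the irreducible real representations of $H$.
  The $\lambda$--eigenspace is reducible precisely if $\sum d_\alpha\geq2$.
  By Theorem~\ref{Thm_BN}, this happens on a subset of codimension at least two.
  Its projection to $\ell^1$ has codimension at least one, so it is meager.
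\end{proof}

\part{Super-rigidity in dimension four}
\label{Part_Four}

\section{The range of validity of generic super-rigidity}

In this part, $(M,\omega)$ is a closed symplectic $4$--manifold and $\sJ$ is the space of
compatible almost complex structures, with the $C^\infty$--topology.
Let $J\in\sJ$ and let $u\co(\Sigma,j)\to(M,J)$ be a $J$--holomorphic immersion of a closed, connected
surface of genus $g$, with normal bundle $N$.
Its \textbf{normal Cauchy--Riemann operator} $\fd^N_{u,J}\co\Gamma(N)\to\Omega^{0,1}(\Sigma,N)$ is induced by
\begin{equation}
  \label{Eq_Normal}
  s\mapsto\tfrac12\bigl(\nabla s+J\circ\nabla s\circ j+(\nabla_sJ)\circ\rd u\circ j\bigr),
\end{equation}
with $\nabla$ a torsion-free connection on $TM$.
The index of $u$ is the index of this operator, which is $2\deg N+2-2g$.
If $\pi\co\tilde\Sigma\to\Sigma$ is a holomorphic branched cover,
then the normal operator of $u\circ\pi$ is the pullback $\pi^*\fd^N_{u,J}$ \cite[Proposition 2.3.3]{DW20}.
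A map is \textbf{rigid} if its normal operator is injective.
A simple map is \textbf{super-rigid} if it and all its multiple covers are rigid.

\begin{theorem}
  \label{Thm_Four}
  The following are equivalent:
  \begin{enumerate}
  \item For a comeager set of $J\in\sJ$, every simple $J$--holomorphic map of index zero is super-rigid.
  \item The same holds for a dense set of $J\in\sJ$.
  \item No $J\in\sJ$ admits a simple $J$--holomorphic immersion of index zero and genus at least two.
  \end{enumerate}
  If such an immersion of genus $g\geq2$ exists for some element of $\sJ$,
  then every $J$ in a non-empty open subset of $\sJ$ admits a simple, rigid $J$--holomorphic immersion
  of index zero and genus $g$ with a double cover which is not rigid.
\end{theorem}

\begin{example}
  Let $g\geq2$.
  A smooth curve of bidegree $(2,g+1)$ in $\CC P^1\times\CC P^1$ has genus $g$ and self-intersection number $4g+4$.
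  After $3g+5$ of its points are blown up, its proper transform has index zero.
  Hence generic super-rigidity fails in every genus $g\geq2$.
  In particular, the restrictions on dimension and genus in \cite[Theorem A]{Wen23} are optimal.
\end{example}

\begin{example}
  Suppose that $M$ is minimal with $b^+>1$ and that its canonical class satisfies $K_M^2>0$.
  By Taubes \cite{Tau96b}, $K_M$ is Poincar\'e dual to an embedded symplectic surface.
  Some component $C$ satisfies $K_M\cdot C=C^2>0$.
  By the adjunction formula it has genus $C^2+1$ and index zero.
  Thus generic super-rigidity fails on every such $M$.
\end{example}

\begin{remark}
  Super-rigid curves of higher genus do exist in dimension four:
  Lee and Parker \cite{LP07} obtain them from canonical divisors of K\"ahler surfaces,
  for special almost complex structures.
  This is why the proof below has to modify $J$.
\end{remark}

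\section{Squares of two-valued solutions}

Let $N$ be a Hermitian line bundle of degree $g-1$ over $\Sigma$, and let $\fd$ be a real Cauchy--Riemann operator on $N$.
Decompose $\fd=\delbar+\mathfrak a$ into its complex linear and anti-linear parts.
Denote by $\delbar_2$ the operator induced by $\delbar$ on $N^2:=N\otimes_\CC N$.
Define $\alpha\in\Omega^{0,1}(\Sigma,N^2)$ by $s\otimes\mathfrak a(s)=|s|^2\alpha$.
If $q=s^2$, then
\begin{equation}
  \label{Eq_Square}
  \delbar_2q+2|q|\alpha=2\,s\otimes\fd s.
\end{equation}

\begin{definition}
  The operator $\fd$ is \textbf{nearly holomorphic} if $\delbar_2\co W^{1,4}\to L^4$ has a bounded
  right inverse $R$ with $2\|R\|_{L^4\to C^0}\|\alpha\|_{L^4}<1$.
\end{definition}

Since $W^{1,4}\subset C^0$, this property persists under perturbations of $(j,\fd)$ which are
$C^0$--small in the first order coefficients and $L^4$--small in the zeroth order coefficients.
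The same is true of the invertibility of $\fd\co W^{1,4}\to L^4$.

\begin{prop}
  \label{Prop_Double}
  If $g\geq2$ and $\fd$ is injective and nearly holomorphic,
  then there is a connected, possibly branched, double cover $\pi\co\tilde\Sigma\to\Sigma$ with $\ker\pi^*\fd\neq0$.
\end{prop}

\begin{proof}
  The complex index of $\delbar_2$ is $g-1>0$.
  Choose a non-zero $q_0\in\ker\delbar_2$.
  The map $q\mapsto q_0-2R(|q|\alpha)$ is a contraction of the space of continuous sections of $N^2$.
  Its fixed point $q$ is non-zero, lies in $W^{1,4}$, and satisfies
  \[
    \delbar_2q+2|q|\alpha=0.
  \]
  In particular, $\delbar_2q=\beta q$ for a bounded $(0,1)$--form $\beta$.
  Solving $\delbar\phi=\beta$ locally with $\phi\in W^{1,4}$ shows that $e^{-\phi}q$ is holomorphic.
  Hence the zero set $Z$ of $q$ is finite.

  Over $\Sigma\setminus Z$, the square roots of $q$ in $N$ form an unbranched double cover.
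  It extends to a holomorphic map $\pi\co\tilde\Sigma\to\Sigma$ of closed Riemann surfaces.
  The tautological section $s$ of $\pi^*N$ is bounded.
  Away from the finite set $\pi^{-1}(Z)$ it is locally of class $W^{1,4}$ and,
  by \eqref{Eq_Square}, solves $(\pi^*\fd)s=0$.
  Cut-off functions at scale $\varepsilon$ around these points have gradients of $L^1$--norm $O(\varepsilon)$.
  Thus $s$ is a weak solution on all of $\tilde\Sigma$, and it is smooth by elliptic regularity.
  If $\tilde\Sigma$ were disconnected, then $s$ would give a non-zero element of $\ker\fd$.
\end{proof}

\section{An open set on which super-rigidity fails}

The following is an integrated form of \cite[Proposition 2.2.1]{DW20}.

\begin{lemma}
  \label{Lem_Realize}
  Let $J_0\in\sJ$ and let $u$ be a $J_0$--holomorphic immersion.
  Let $A$ be a real linear bundle map from $N$ to $\Lambda^{0,1}T^*\Sigma\otimes_\CC N$
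  supported in the set of injective points of $u$.
  There is a $J_1\in\sJ$ which agrees with $J_0$ along $u(\Sigma)$ and satisfies $\fd^N_{u,J_1}=\fd^N_{u,J_0}+A$.
\end{lemma}

\begin{proof}
  Use the metric $\omega(\cdot,J_0\cdot)$ to split $u^*TM=T\Sigma\oplus N$.
  For $s\in N$ define the anti-linear map $Z_s:=-2(As)\circ j\co T\Sigma\to N$.
  The endomorphism $Z_s+Z_s^*$ is symmetric and anti-commutes with $J_0$.
  Using a tubular neighborhood of the support of $A$ and a cut-off function,
  choose a field $Y$ of such endomorphisms of $TM$ which vanishes along $u(\Sigma)$ and satisfies
  $\nabla_sY=Z_s+Z_s^*$.
  Then $J_1:=J_0\exp(-J_0Y)$ belongs to $\sJ$.
  Along $u(\Sigma)$ we have $J_1=J_0$ and $\nabla J_1=\nabla J_0+\nabla Y$.
  The assertion follows from \eqref{Eq_Normal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Four}]
  For a comeager set of $J$, simple maps of index zero are immersed \cite[Appendix A]{Wen23},
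  and those of genus at most one are super-rigid \cite[Theorem A]{Wen23}.
  Thus (3) implies (1).
  By Baire's theorem, (1) implies (2).
  It remains to prove the final assertion, which shows that (2) implies (3).

  Let $u$ be a simple $J_0$--holomorphic immersion of index zero and genus $g\geq2$.
  Then $\deg N=g-1$.
  Choose a holomorphic structure $\delbar$ on $N$ which lies outside the theta divisor and is not one of the
  finitely many square roots of $K_\Sigma$.
  The first condition says that $\delbar$ is invertible.
  The second gives $H^1(N^2)=H^0(K_\Sigma\otimes N^{-2})^*=0$, so $\delbar$ is nearly holomorphic.

  Since $u$ is simple, it has only finitely many non-injective points \cite[Appendix E]{MS12}.
  Choose a function $\rho\in C^\infty(\Sigma,[0,1])$ which vanishes near them and for which $\|1-\rho\|_{L^4}$ is small.
  Lemma~\ref{Lem_Realize} with $A:=\rho(\delbar-\fd^N_{u,J_0})$ produces $J_1\in\sJ$ with
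  \[
    \fd^N_{u,J_1}=\delbar-(1-\rho)(\delbar-\fd^N_{u,J_0}).
  \]
  This is an $L^4$--small zeroth order perturbation of $\delbar$, so it is invertible and nearly holomorphic.

  Surjectivity of the normal operator means that $u$ is a regular point of the moduli space
  \cite[Proposition 2.1.7]{DW20}.
  By the implicit function theorem, for every $J$ near $J_1$ there is a $J$--holomorphic map $(u_J,j_J)$
  which converges to $(u,j)$ in $C^\infty$ as $J\to J_1$.
  For $J$ in a sufficiently small neighborhood of $J_1$, the map $u_J$ is a simple immersion of index zero,
  and its normal operator is again invertible and nearly holomorphic.
  Thus $u_J$ is rigid, and by Proposition~\ref{Prop_Double} it has a double cover which is not.
\end{proof}

\begin{thebibliography}{Tau96b}

\bibitem[Bag24]{Bag24}
N.~Bagherifard.
\textit{Counting minimal tori in Riemannian manifolds}.
arXiv:2412.11103 (2024).

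\bibitem[BP01]{BP01}
J.~Bryan and R.~Pandharipande.
\textit{BPS states of curves in Calabi--Yau 3--folds}.
Geom. Topol. 5 (2001), 287--318.

\bibitem[DW20]{DW20}
A.~Doan and T.~Walpuski.
\textit{Equivariant Brill--Noether theory for elliptic operators and super-rigidity of $J$--holomorphic maps}.
arXiv:2006.01352; Forum Math. Sigma 11 (2023).
Numbering refers to the version of June 2020.

\bibitem[Eft16]{Eft16}
E.~Eftekhary.
\textit{On finiteness and rigidity of $J$--holomorphic curves in symplectic three-folds}.
Adv. Math. 289 (2016), 1082--1105.

\bibitem[GK23]{GK23}
J.~Greilhuber and W.~Kepplinger.
\textit{On Arnold's transversality conjecture for the Laplace--Beltrami operator}.
arXiv:2312.16939 (2023).

\bibitem[Joh69]{Joh69}
J.~Johnson.
\textit{K\"ahler differentials and differential algebra}.
Ann. of Math. 89 (1969), 92--98.

\bibitem[LP07]{LP07}
J.~Lee and T.~H.~Parker.
\textit{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}.
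J. Differential Geom. 77 (2007), 483--513.

\bibitem[MS12]{MS12}
D.~McDuff and D.~Salamon.
\textit{$J$--holomorphic curves and symplectic topology}.
Second edition, American Mathematical Society, 2012.

\bibitem[MS26]{MS26}
E.~Morozov and E.~Shelukhin.
\textit{Generic equivariant simplicity of the spectrum of Laplace-type operators with finite symmetry}.
arXiv:2611.15832 (2026).

\bibitem[Pli61]{Pli61}
A.~Pli\'s.
\textit{A smooth linear elliptic differential equation without any solution in a sphere}.
Comm. Pure Appl. Math. 14 (1961), 599--617.

\bibitem[Tau96a]{Tau96a}
C.~H.~Taubes.
\textit{Counting pseudo-holomorphic submanifolds in dimension 4}.
J. Differential Geom. 44 (1996), 818--893.

\bibitem[Tau96b]{Tau96b}
C.~H.~Taubes.
\textit{$\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves}.
J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[Tay11]{Tay11}
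M.~E.~Taylor.
\textit{Partial differential equations II}.
Second edition, Springer, 2011.

\bibitem[Wen23]{Wen23}
C.~Wendl.
\textit{Transversality and super-rigidity for multiply covered holomorphic curves}.
Ann. of Math. 198 (2023), 93--230; arXiv:1609.09867.

\end{thebibliography}

\end{document}
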